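\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{array,longtable,booktabs}
\usepackage[letterpaper,left=1.25in,right=1.25in,top=1in,bottom=1in]{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Remark}[Proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calR}{\mathcal R}
\newcommand{\per}{\mathfrak p}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\hex}{h_{\rm ex}}
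\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Imag}{Im}

\title{Magnetic vortices do not bind in the type-II regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the quartic Abelian Higgs, or magnetic Ginzburg--Landau, energy in
the plane, without symmetry assumptions. For every coupling $\beta>1$ we prove
that its infimum in degree $n$ is $|n|$ times the energy of the unit vortex,
and that the infimum is attained only for $n=0,\pm1$. This settles the
type-II conjecture of Jaffe and Taubes for energy minimizers, which Rivi\`ere
had proved for large $\beta$. On flat tori the lower bound holds with an
additional repulsion term that depends only on the area per flux quantum. It
follows that Abrikosov's formula for the lower critical field is exact for
every $\beta>1$, and that at distance $\varepsilon$ above this field the
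vortex density is of order $|\log\varepsilon|^{-2}$. The proof uses the
monotonicity of the unit vortex to bound the excess energy from below by a sum
of squares. This is a nonlinear counterpart of the positive quadratic-form
identity which Avadanei and Schlag used for the interface of a giant vortex.
The degree enters through a version of the vortex-ball construction, based on
parallel sets, which is exact on the unit vortex.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In the Ginzburg--Landau theory, magnetic flux enters a superconductor in the
form of quantized vortices, as discovered by Abrikosov \cite{Abrikosov}. The
same objects are the cross-sections of the Nielsen--Olesen strings \cite{NO}
of the Abelian Higgs model. For a complex field $\varphi$ and a vector
potential $A$ on $\RR^2$, the dimensionless energy is
\begin{equation}\label{eq:energy}
 E(\varphi,A)=\int\calE\dd x,\qquad
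 \calE=|D\varphi|^2+\frac12B^2+V(|\varphi|),\qquad
 V(\rho)=\frac\beta2(1-\rho^2)^2,
\end{equation}
where $D=\nabla-iA$ and $B=\curl A=\partial_1A_2-\partial_2A_1$. The coupling
is related to the Ginzburg--Landau parameter by $\beta=2\kappa^2$.
Configurations of finite energy carry an integer degree $n$, the number of
flux quanta.

At $\beta=1$, Bogomolny's identity \cite{Bogomolny} gives $E\ge2\pi|n|$, and
Taubes \cite{Taubes} showed that equality is attained with the vortices in
arbitrary positions. In the type-II regime $\beta>1$ vortices are expected to
repel, as is seen numerically for two vortices in Jacobs--Rebbi \cite{JR}.
Jaffe and Taubes \cite[Ch.~III]{JT} conjectured that in this regime stable
solutions exist only in the degrees $0,\pm1$. For energy minimizers the
conjecture says that no cluster of vortices is bound: if $|n|\ge2$, every
configuration costs strictly more than $|n|$ unit vortices at infinite
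distance from each other.

Rivi\`ere \cite{Riviere} proved the conjecture for minimizers when $\beta$ is
sufficiently large; see also Pacard--Rivi\`ere \cite{PR}. For general
$\beta>1$, the results known to us concern special configurations. Gustafson
and Sigal \cite{GS} proved that the radial vortex is linearly stable for
$|n|=1$ and unstable for $|n|\ge2$, and in \cite{GSdyn} they derived the
repulsive interaction of widely separated vortices. Murakami \cite{Murakami}
recently proved uniqueness of the radial profiles, and Wang--Wei--Ye
\cite{WWY} showed that the radial vortex of degree two is nondegenerate with
Morse index two. These results do not exclude a non-radial bound state, and
non-radial solutions of finite energy do exist, by the work of Ting--Wei
\cite{TW}. In this paper we prove the conjecture for minimizers for every
$\beta>1$ and every degree.

The only solution we need to understand is the radial vortex of degree one. In
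polar coordinates $(r,\vartheta)$ it is
\begin{equation}\label{eq:ansatz}
 \varphi_*=f(r)e^{i\vartheta},\qquad A_*=(1-a(r))\dd\vartheta,
\end{equation}
where
\begin{equation}\label{eq:vortex}
 f''+\frac1rf'=\frac{a^2}{r^2}f-\beta f(1-f^2),\qquad
 a''-\frac1ra'=2af^2,
\end{equation}
and $f(0)=a(\infty)=0$, $f(\infty)=a(0)=1$. We call it the \emph{unit vortex}
and write $E_*=E(\varphi_*,A_*)$. Throughout the paper $\beta>1$ is fixed, and
positive constants $c,C$ depend only on $\beta$.

\subsection{The degree and main results}

A \emph{configuration} on $\RR^2$ is a pair
$(\varphi,A)\in H^1_{\rm loc}(\RR^2;\CC)\times H^1_{\rm loc}(\RR^2;\RR^2)$ of
finite energy. Its degree is
\begin{equation}\label{eq:degree}
 \deg(\varphi,A)=\frac1{2\pi}\int\mu\dd x,\qquad
 \mu=2J+(1-|\varphi|^2)B,\qquad
 J=\Imag(\overline{D_1\varphi}\,D_2\varphi).
\end{equation}
One has $|\mu|\le\calE$ and $\mu=B+\curl\Imag(\bar\varphi D\varphi)$. Thus for
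fields which approach the vacuum rapidly, $2\pi\deg(\varphi,A)$ is the
magnetic flux. The degree is always an integer; see Lemma~\ref{lem:approx}.

\begin{Theorem}\label{thm:plane}
Let $\beta>1$. For every $n\in\ZZ$,
\begin{equation}\label{eq:main}
 \inf\{E(\varphi,A):\deg(\varphi,A)=n\}=|n|E_* .
\end{equation}
If $|n|\ge2$, the infimum is not attained. If $|n|=1$, it is attained only by
the unit vortex or its conjugate $(\bar\varphi_*,-A_*)$, up to translations
and gauge transformations.
\end{Theorem}

The theorem concerns global minimizers in a degree class. It does not exclude
local minimizers of higher energy, so that the stronger reading of the
conjecture, in which stable means linearly stable, is not settled here.

Our second theorem quantifies the repulsion for periodic states. Let $X$ be a
flat two-dimensional torus of area $|X|$. A configuration of degree $n$ on $X$
consists of an $H^1$ section $\varphi$ and an $H^1$ unitary connection of a
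Hermitian line bundle of degree $n$, so that $\int_XB\dd x=2\pi n$. The
integral in \eqref{eq:energy} is then taken over $X$.

\begin{Theorem}\label{thm:torus}
Let $\beta>1$. There is $c>0$ such that, on every flat torus $X$, every
configuration of degree $n\ne0$ satisfies
\begin{equation}\label{eq:torus}
 E(\varphi,A)\ge|n|\left(E_*+c\,\frac{e^{-2\sqrt2\,d}}{(1+d)^2}\right),
 \qquad\text{where}\quad\pi d^2=\frac{|X|}{|n|}.
\end{equation}
\end{Theorem}

The constant depends neither on $n$ nor on the shape of $X$. In an applied
field $\hex\ge0$ one minimizes, over configurations of all degrees, the Gibbs
energy
\[
 \calG(\varphi,A)=E(\varphi,A)-\hex\int_XB\dd x .
\]
Minimizers exist by the direct method, since $E\ge2\pi^2n^2/|X|$ leaves only
finitely many degrees in competition. The \emph{Meissner states}, for which
$|\varphi|=1$ and $D\varphi=0$, have $\calG=0$. Abrikosov \cite{Abrikosov}
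obtained the lower critical field by comparing them with one isolated vortex,
which presupposes that vortices do not bind. Dilute vortex lattices near this
field were constructed by Sigal--Tzaneteas \cite{ST}. Theorem~\ref{thm:torus}
gives the matching lower bound for all periodic states.

\begin{Corollary}\label{cor:field}
Let $\beta>1$ and $h_{c_1}=E_*/(2\pi)$. If $0\le\hex\le h_{c_1}$, then on
every flat torus the Meissner states are the only minimizers of $\calG$. There
are $\varepsilon_0,c,C>0$ such that, if $\hex=h_{c_1}+\varepsilon$ with
$0<\varepsilon<\varepsilon_0$ and $X$ is a square torus of side at least
$C|\log\varepsilon|$, then the degree $n$ of every minimizer satisfies
\begin{equation}\label{eq:density}
 \frac{c}{|\log\varepsilon|^2}\le\frac n{|X|}\le\frac{C}{|\log\varepsilon|^2}.
\end{equation}
\end{Corollary}

In particular, the vortex density does not jump at $h_{c_1}$ in the limit of
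infinite volume, however close $\beta>1$ is to the self-dual value.

\subsection{Overview of the proof}

Put $\rho=|\varphi|$ and, where $\rho>0$, let
$Q=\rho^{-2}\Imag(\bar\varphi D\varphi)$. With
$\nabla^\perp=(-\partial_2,\partial_1)$, smooth fields satisfy
\begin{equation}\label{eq:polar}
 |D\varphi|^2=|\nabla\rho|^2+\rho^2|Q|^2,\qquad
 J=\rho\,\nabla^\perp\rho\cdot Q,\qquad \curl Q=-B
 \qquad\text{on }\{\rho>0\}.
\end{equation}
For the unit vortex, $|Q|$ and $B$ are
\begin{equation}\label{eq:gammab}
 \gamma=\frac ar,\qquad b=-\frac{a'}r .
\end{equation}

\medskip
\noindent\emph{A positive representation from monotonicity.}
Our lower bound resembles an identity of Avadanei and Schlag \cite[Lemma~3.7]{AS}. They prove
non-degeneracy of the normal-to-superconducting interface by noting that
monotonicity makes its translation mode $(p,q)$ positive, after a change of
sign. Dividing a perturbation $(v_1,v_2)$ by this mode turns the second
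variation into a sum of squares, in which the Higgs--magnetic cross term
becomes a multiple of $(v_1/p-v_2/q)^2$. The squares vanish only for
translations. Positivity of the translation mode is also central in \cite{GS}.

For the unit vortex, the components of the translation mode are the positive
functions $f'$, $\gamma f$ and $b$. We divide the fields themselves by these
functions, evaluated at the radius $R(x)=f^{-1}(\rho(x))$ where the unit
vortex has the same modulus. The outcome, for all $n\ge1$, is
\begin{equation}\label{eq:overview}
 E-nE_*\ge\int_{\{0<\rho<1\}}f'^2\left[
 (1-\theta)\left(\frac{|\nabla\rho|}{f'}-1\right)^2
 +\theta\left|\frac{\nabla^\perp\rho}{f'}-\frac Q\gamma\right|^2\right]\dd x
\end{equation}
with an explicit weight $0<\theta<1$. For a minimizer the squares vanish only
on a translate of the unit vortex, and Theorem~\ref{thm:plane} follows.

The use of a monotone radial profile as a coordinate on the target also
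appears in two recent papers. Di~Fratta--Muratov--Simon--Slastikov \cite{DMSS}
calibrate the degree-one magnetic skyrmion by weighted Jacobians and
divergences, and Liu--Zhao \cite{LZ} classify stable solutions of the
Ginzburg--Landau equation without magnetic field. One of our terms is a
weighted Jacobian as in \cite{DMSS}. The others are not null Lagrangians, and
come from the following geometric estimate.

\medskip
\noindent\emph{Parallel sets in place of vortex balls.}
Jerrard \cite{Jerrard} and Sandier \cite{Sandier} obtain lower bounds
proportional to the degree by covering the set where $\rho$ is small with
balls, which then grow and merge; see also \cite{SS}. Their estimates lose a
constant per vortex, which we cannot afford. In Section~\ref{sec:growth} we
grow the sublevel set $\{R\le r\}$ itself at unit speed, moving at most $n$ of
its components at any time. By Sz.-Nagy's form of the Steiner inequality
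\cite{Nagy}, the area swept out by time $t$ is at most $\ell t+\pi nt^2$,
where $\ell$ is the initial perimeter. This bound is linear in $(\ell,n)$ and
exact for a disc. We test the flux quantization against a function constant on
the moving fronts, in the spirit of the method of parallels \cite{PW}, and
then average over all levels $r$.

\medskip
\noindent\emph{Choice of the weights.}
The averaging involves two functions, the slope $\eta$ of the test function
and the weight $w'$ given to each level. Exactness on the unit vortex
determines $w$ in terms of $\eta$ and of the radial stress $P$ of the vortex.
The hypothesis $\beta>1$ enters in Section~\ref{sec:radial}, where we show
that $f'/(\gamma f)$ decreases from the value one, and deduce $0<P<2f^2/r^2$.
In Section~\ref{sec:weights} these two facts lead to an explicit $\eta$ for
which all the required signs hold. In Section~\ref{sec:lower} we integrate
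over the levels. The magnetic and virial identities, which locate the
interface in \cite{AS}, identify the resulting constant with $E_*$. The
theorems are proved in Section~\ref{sec:proofs}.

\section{The radial unit vortex}\label{sec:radial}

The following facts are classical. They go back to Berger--Chen \cite{BC}; see
also \cite{GS} and, in the present normalization, \cite[Proposition~2.1]{AS}.

\begin{Proposition}\label{prop:profile}
The system \eqref{eq:vortex} has a solution for which \eqref{eq:ansatz} is
smooth on $\RR^2$ and
\[
 0<f<1,\qquad 0<a<1,\qquad f'>0,\qquad a'<0\qquad\text{for }r>0 .
\]
At the origin $f=c_*r+O(r^3)$ with $c_*>0$, and $a=1-O(r^2)$. At infinity
$1-f$, $a$ and their first derivatives decay exponentially.
\end{Proposition}

We fix such a solution. It is unique by \cite{Murakami}, but we do not use
this. Smoothness at the origin gives $f'=c_*+O(r^2)$ and $b(0)<\infty$. The
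functions \eqref{eq:gammab} satisfy
\begin{equation}\label{eq:firstorder}
 \gamma'=-\frac\gamma r-b,\qquad b'=-2\gamma f^2 .
\end{equation}
Hence both are strictly decreasing, $\gamma$ from $\infty$ to $0$ and $b$ from
$b(0)$ to $0$.

\subsection{The Bogomolny ratio}

Define
\begin{equation}\label{eq:tau}
 \tau=\frac{f'}{\gamma f},\qquad y=\frac{rf'}{f}=a\tau .
\end{equation}
At $\beta=1$ one would have $\tau\equiv1$. The inequality $\tau<1$ for
$\beta>1$ is due to Gustafson--Sigal \cite{GS}. We also need monotonicity, and
one identity gives both.

\begin{Lemma}\label{lem:tau}
On $(0,\infty)$ one has $0<\tau<1$ and $\tau'\le0$. In particular $0<y<1$.
\end{Lemma}

\begin{proof}
Clearly $\tau>0$ and $\tau(0+)=1$. Substituting $f'=\tau\gamma f$ in the first
equation of \eqref{eq:vortex} and using \eqref{eq:firstorder}, we find
\[
 Z:=\gamma\tau'=\gamma^2(1-\tau^2)+\tau b-\beta(1-f^2).
\]
One more differentiation gives
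\[
 Z'=\left(\frac b\gamma-2\gamma\tau\right)Z+2\gamma f^2\,\Xi,\qquad
 \Xi=(\beta-1)\tau-g(1-\tau^2),\qquad g=\frac{\gamma/r+b}{f^2}.
\]
The function $g$ is positive and strictly decreasing. Since
$(\log(af^2))'=-b/\gamma+2\gamma\tau$, the function $W=af^2Z$ satisfies
\begin{equation}\label{eq:W}
 W'=2a\gamma f^4\,\Xi .
\end{equation}
It has the sign of $\tau'$, and the formula
$W=a(\gamma^2f^2-f'^2)+rff'b-\beta af^2(1-f^2)$ shows that
$W(0+)=W(\infty)=0$.

Suppose that $\tau>1$ somewhere. Since $\tau(0+)=1$, there is $r_0$ with
$\tau(r_0)>1$ and $W(r_0)>0$. Wherever $\tau\ge1$ we have $\Xi>0$. By
\eqref{eq:W}, both $\tau$ and $W$ therefore keep increasing on $[r_0,\infty)$,
contrary to $W(\infty)=0$. Thus $\tau\le1$.

Suppose next that $(r_1,r_2)$, with $0\le r_1<r_2\le\infty$, is a component of
$\{W>0\}$. Then $W$ tends to zero at both ends. On this interval $\tau$ is
increasing and $\tau\le1$, so $\Xi$ is increasing. As $W$ rises from zero,
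$\Xi$ is positive at points arbitrarily close to $r_1$, and hence on the whole
interval. Then $W$ is increasing there, a contradiction. Thus $\tau'\le0$.

Finally, if $\tau(r_0)=1$ for some $r_0>0$, then $\tau=1$ and $W=0$ on
$(0,r_0)$, while $\Xi=\beta-1>0$ there. This contradicts \eqref{eq:W}.
\end{proof}

\subsection{The radial stress and the virial identity}

Up to sign, the radial component of the stress tensor of the unit vortex is
\begin{equation}\label{eq:P}
 P=\gamma^2f^2-f'^2+V(f)-\frac12b^2 .
\end{equation}
For a flat interface the corresponding quantity vanishes, by the Hamiltonian
identity. Here \eqref{eq:vortex} and \eqref{eq:firstorder} give
\begin{equation}\label{eq:Pprime}
 P'=-\frac2r(\gamma^2f^2-f'^2)=-\frac2r\gamma^2f^2(1-\tau^2).
\end{equation}

\begin{Lemma}\label{lem:P}
One has $0<P<2f^2/r^2$ on $(0,\infty)$, and $b(0)^2<\beta$. Moreover,
\begin{equation}\label{eq:Estar}
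 \frac{E_*}{2\pi}=b(0)-\int_0^\infty rP\dd r .
\end{equation}
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:tau}, $P$ decreases strictly to zero. Hence $P>0$, and
$\frac12(\beta-b(0)^2)=P(0+)>0$. Next,
\[
 \left(\frac{2f^2}{r^2}-P\right)'
 =\frac{2f^2}{r^3}\bigl(2(y-1)+a^2-y^2\bigr)
 =-\frac{2f^2}{r^3}\bigl((1-y)^2+1-a^2\bigr)<0 .
\]
Since $2f^2/r^2-P$ tends to zero at infinity, it is positive.

Integrating $(ab)'=-r(b^2+2\gamma^2f^2)$ and $(r^2P)'=r(2V(f)-b^2)$ gives the
magnetic and virial identities, cf.\ \cite[Sections~4 and~9]{AS}:
\[
 b(0)=\int_0^\infty r(b^2+2\gamma^2f^2)\dd r,\qquad
 \int_0^\infty r\bigl(2V(f)-b^2\bigr)\dd r=0 .
\]
By the first, the right side of \eqref{eq:Estar} equals
$\int_0^\infty r(f'^2+\gamma^2f^2+\frac32b^2-V(f))\dd r$. Adding the second
turns this into $E_*/(2\pi)$.
\end{proof}

\section{Weights generated by the monotone profile}\label{sec:weights}

\subsection{Construction of the weights}

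\begin{Definition}\label{def:weights}
For $r>0$ set
\begin{equation}\label{eq:weights}
 \zeta(r)=\exp\int_r^\infty\frac{y^2}s\dd s,\qquad
 \eta=\gamma f^2\zeta,\qquad
 \Psi(r)=\int_r^\infty\frac{\gamma\eta}s\dd s,\qquad
 w=\frac P\Psi,
\end{equation}
and define $\theta(r)$ by $w\zeta=2(1-\theta\tau^2)$.
\end{Definition}

\begin{Lemma}\label{lem:weights}
The following statements hold on $(0,\infty)$.
\begin{enumerate}
\item[(i)] The function $\eta$ is positive and bounded, and $\eta'<0$. The
quotient $\eta/\gamma$ increases to $1$. The functions $\eta,\eta',\Psi$ decay
exponentially, and $r\Psi$ is bounded.
\item[(ii)] One has $w(0+)=0$, $w'>0$, $w\le2$ and $0<\theta<1$.
\item[(iii)] One has
\begin{equation}\label{eq:split}
 w\eta=2\gamma f^2(1-\theta\tau^2),\qquad
 -b'=w\eta+2\theta\tau ff',\qquad
 r\Psi w'=2(1-\theta)f'^2 .
\end{equation}
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $y<a$, the function $\zeta$ is finite and decreases strictly to $1$. By
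\eqref{eq:firstorder},
\[
 \frac{\eta'}\eta=-\frac{(1-y)^2}r-\frac b\gamma<0,\qquad
 \left(\log\frac\eta\gamma\right)'=\frac{y(2-y)}r>0 .
\]
The first expression is integrable at the origin because $y=1+O(r^2)$, so
$0<\eta(0+)<\infty$. Also $\eta/\gamma=f^2\zeta\to1$ at infinity. Hence
$\eta\le\gamma$, $|\eta'|\le\gamma/r+b$ and $\Psi\le\eta/r$. This proves (i).

We have $\Psi(0+)=\infty$ and $P$ is bounded, so $w(0+)=0$. Put
$m=2(1-\tau^2)/\zeta$. By Lemma~\ref{lem:tau}, $m$ is strictly increasing with
values in $(0,2)$, and \eqref{eq:Pprime} reads
\[
 P(r)=\int_r^\infty m\,\frac{\gamma\eta}s\dd s .
\]
Thus $w(r)$ is a weighted average of $m$ over $(r,\infty)$, and $m<w\le2$. The
inequality $m<w$ is equivalent to $\theta<1$. Differentiating $w\Psi=P$ gives
\[
 r\Psi w'=\gamma\eta(w-m)=2(1-\theta)\tau^2\gamma^2f^2=2(1-\theta)f'^2>0 .
\]
For the other bound on $\theta$ we use Lemma~\ref{lem:P}:
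\[
 (\zeta P-2\Psi)'=\frac\zeta r\bigl(2f'^2-y^2P\bigr)
 =\frac{\zeta y^2}r\left(\frac{2f^2}{r^2}-P\right)>0 .
\]
Since $\zeta P-2\Psi\to0$ at infinity, $w\zeta<2$, that is, $\theta>0$. The
first identity in \eqref{eq:split} is the definition of $\theta$. The second
follows from it, because $-b'=2\gamma f^2$ and $\tau\gamma f^2=ff'$.
\end{proof}

We shall use three more functions,
\begin{equation}\label{eq:HkN}
 H(r)=\int_r^\infty\eta\dd s,\qquad
 k(r)=\int_r^\infty2\theta\tau ff'\dd s,\qquad
 N(r)=\int_r^\infty\bigl(\gamma|\eta'|+b\eta\bigr)\dd s .
\end{equation}
They are positive and decreasing, and $H$ and $k$ are bounded. By
\eqref{eq:firstorder} and \eqref{eq:split},
\begin{equation}\label{eq:Nidentities}
 N=\gamma\eta-\Psi=-(r\Psi)',\qquad
 b(r)=k(r)+\int_r^\infty w\eta\dd s .
\end{equation}

\subsection{The positive representation}

For $R\in[0,\infty]$ put $w_R(s)=w(\min\{s,R\})$, and for $q,\xi\ge0$ define
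\begin{equation}\label{eq:LambdaM}
\begin{split}
 \Lambda_R(q)&=\int_0^\infty w_R(s)\,(q-\gamma(s))_+\,|\eta'(s)|\dd s,\\
 M_R(\xi)&=\bigl(b(R)-w(R)H(R)\bigr)\xi
          +\int_0^\infty w_R(s)\,(\xi-b(s))_+\,\eta(s)\dd s .
\end{split}
\end{equation}
Values at $0$ and $\infty$ are understood as limits. These two functions will
arise from the integration over the levels in Section~\ref{sec:lower}.

\begin{Lemma}\label{lem:LambdaM}
Let $q,\xi\ge0$. If $0<R<\infty$, then, with all profiles evaluated at $R$,
\begin{equation}\label{eq:LambdaMbound}
 \Lambda_R(q)+M_R(\xi)\le
 (1-\theta\tau^2)f^2q^2+\frac12\xi^2+V(f)-(1-\theta)f'^2 .
\end{equation}
At the endpoints,
\begin{equation}\label{eq:endpoints}
 \Lambda_0=0,\qquad M_0(\xi)\le\frac12\xi^2+V(0),\qquad
 \Lambda_\infty(q)\le q^2,\qquad M_\infty(\xi)\le\frac12\xi^2 .
\end{equation}
\end{Lemma}

\begin{proof}
Let $0<R<\infty$. Every $q>0$ equals $\gamma(t)$ for a unique $t$, and then
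\[
 \Lambda_R'(q)=\int_t^\infty w_R|\eta'|\dd s\le w(R)\eta(t),
\]
with equality if $t\ge R$. Put $\nu=w(R)\eta(R)/\gamma(R)$. Since
$\eta/\gamma$ is increasing, $\Lambda_R'(q)\ge\nu q$ for $q\le\gamma(R)$ and
$\Lambda_R'(q)\le\nu q$ for $q\ge\gamma(R)$. Hence
$\Lambda_R(q)-\frac12\nu q^2$ is maximal at $q=\gamma(R)$.

For $\xi>0$, let $t\ge0$ be given by $b(t)=\min\{\xi,b(0)\}$. Then
\[
 M_R'(\xi)=b(R)+\int_t^Rw_R\,\eta\dd s .
\]
By \eqref{eq:split}, $0\le w_R\eta\le-b'$. Thus $M_R'(\xi)\ge\xi$ for
$\xi\le b(R)$ and $M_R'(\xi)\le\xi$ for $\xi\ge b(R)$. Hence
$M_R(\xi)-\frac12\xi^2$ is maximal at $\xi=b(R)$.

At the two maximum points, \eqref{eq:Nidentities} gives
\[
 \Lambda_R(\gamma)+M_R(b)=b^2+w(\gamma\eta-N)=b^2+w\Psi=b^2+P .
\]
Since $\nu=2f^2(1-\theta\tau^2)$, we obtain
\[
 \Lambda_R(q)+M_R(\xi)\le
 P+\frac12b^2+\frac12\xi^2+(1-\theta\tau^2)f^2(q^2-\gamma^2).
\]
Inserting \eqref{eq:P} and $\tau\gamma f=f'$ proves \eqref{eq:LambdaMbound}.

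For $R=0$ we have $w_0=0$ and $M_0(\xi)=b(0)\xi$, and we use $b(0)^2<\beta$.
For $R=\infty$ both functions vanish at zero, and with $t$ as above,
$\Lambda_\infty'(q)\le2\eta(t)\le2q$ and $M_\infty'(\xi)\le b(t)\le\xi$.
\end{proof}

Given a configuration, define $R(x)=f^{-1}(\rho(x))$ where $\rho(x)<1$, and
$R(x)=\infty$ where $\rho(x)\ge1$. With all profiles evaluated at $R(x)$, set
\begin{equation}\label{eq:calF}
 \calF=\Lambda_R(|Q|)+M_R(|B|)
 +\mathbf 1_{\{0<\rho<1\}}\bigl(2(1-\theta)f'|\nabla\rho|+2\theta\tau J\bigr),
\end{equation}
where the first term is zero on $\{\rho=0\}$, and
\begin{equation}\label{eq:calR}
 \calR=\mathbf 1_{\{0<\rho<1\}}\Bigl((1-\theta)\bigl(|\nabla\rho|-f'\bigr)^2
 +\theta\,|\nabla^\perp\rho-\tau\rho Q|^2\Bigr).
\end{equation}
Since $\tau\rho=f'/\gamma$, this is the integrand in \eqref{eq:overview}.

\begin{Proposition}\label{prop:pointwise}
Every smooth configuration satisfies $\calE\ge\calF+\calR$ pointwise.
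\end{Proposition}

\begin{proof}
Where $\rho=0$ or $\rho\ge1$, this follows from \eqref{eq:endpoints} and
\eqref{eq:polar}. Elsewhere $\rho=f(R)$, and \eqref{eq:LambdaMbound} gives
\[
 \calE-\calF\ge|\nabla\rho|^2+\theta\tau^2\rho^2|Q|^2+(1-\theta)f'^2
 -2(1-\theta)f'|\nabla\rho|-2\theta\tau\rho\,\nabla^\perp\rho\cdot Q=\calR .
 \qedhere
\]
\end{proof}

\begin{Remark}
At $\beta=1$ the same formulas give $P=w=0$, $\theta=\tau=1$ and $b=1-f^2$. On
$\{0<\rho<1\}$ one then has $\calF=\mu$, and Proposition~\ref{prop:pointwise}
reduces to Bogomolny's inequality.
\end{Remark}

It remains to prove that $\int\calF\dd x\ge nE_*$ in degree $n\ge1$.

\section{Growth of sets by parallels}\label{sec:growth}

From now on $X$ is either $\RR^2$ or a flat torus. For a nonempty compact
$K\subset X$ and $s\ge0$, write $K_s=\{x:\dist(x,K)\le s\}$, and let $|K|$ be
the area of $K$.

\subsection{The Steiner inequality}

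In the plane the next lemma is due to Sz.-Nagy \cite{Nagy}. We include a proof
which also covers the torus.

\begin{Lemma}\label{lem:Nagy}
If $K\subset X$ is compact and connected, then $s\mapsto|K_s|-\pi s^2$ is
continuous and concave on $[0,\infty)$.
\end{Lemma}

\begin{proof}
Let $\epsilon>0$ and choose a finite set $F\subset K$ with
$K\subset F_\epsilon$. For $s>\epsilon$ the set $F_s$ is connected, being a
union of discs which cover $K$ and are centered on $K$. For $z\in F$ let
$\Pi_z$ be its Voronoi cell. On the torus we take the cell of one lift of $z$
with respect to the full lift of $F$ to $\RR^2$. Each $\Pi_z$ is a convex
polygon, possibly unbounded, and
\[
 \frac{\mathrm d}{\mathrm ds}|F_s|=\lambda(s):=
 \sum_{z\in F}\operatorname{length}\bigl(\Pi_z\cap\{|x-z|=s\}\bigr).
\]
The function $\lambda$ is continuous. It is smooth except at the finitely many
$s$ for which one of the circles meets a vertex of its cell or is tangent to a
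line containing an edge.

Take any other $s>\epsilon$. Then $\partial F_s$ consists of circular arcs of
total angle $\Theta=\lambda(s)/s$, joined at re-entrant corners on the Voronoi
edges. At the $j$-th corner the two radii make the same angle
$\alpha_j\in(0,\pi/2)$ with the edge, and the boundary turns by $-2\alpha_j$.
The distance $s\sin\alpha_j$ from either center to the line of the edge is
independent of $s$. Hence each of the two arcs loses angle at this corner at
the rate $-\alpha_j'=s^{-1}\tan\alpha_j$. By the Gauss--Bonnet formula,
\[
 \lambda'(s)=\Theta-2\sum_j\tan\alpha_j\le\Theta-2\sum_j\alpha_j
 =2\pi\chi(F_s)\le2\pi ,
\]
since $F_s$ is either a connected surface with nonempty boundary or the whole
torus. Thus $|F_s|-\pi s^2$ is concave on $(\epsilon,\infty)$.

We have $K_{s-\epsilon}\subset F_s\subset K_s$. For $s>0$ the set
$\{\dist(\cdot,K)=s\}$ is null, because $|\nabla\dist(\cdot,K)|=1$ almost
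everywhere outside $K$. Hence $|F_s|\to|K_s|$ as $\epsilon\to0$, and concavity
on $(0,\infty)$ passes to the limit. Finally $|K_s|\to|K|$ as $s\downarrow0$.
\end{proof}

For a compact set $K$ with finitely many components, the lemma shows that
\[
 \per(K)=\lim_{s\downarrow0}\frac{|K_s\setminus K|}s\in[0,\infty]
\]
exists and is additive over the components. It is subadditive under finite
unions, and for a smooth compact domain it is the length of the boundary. If
$K$ is connected, concavity and the relation $(K_s)_t=K_{s+t}$ give
\begin{equation}\label{eq:Steiner}
 |K_s\setminus K|\le\per(K)s+\pi s^2,\qquad \per(K_s)\le\per(K)+2\pi s .
\end{equation}

\subsection{The test function}

The components of a sublevel set of $\rho$ may be numerous, and their degrees
may have either sign. The following construction pays the term $\pi s^2$ in
\eqref{eq:Steiner} only $n$ times.

\begin{Proposition}\label{prop:growth}
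Let $\Omega\subset X$ be compact, with finitely many components $\omega_i$ and
with $\ell=\per(\Omega)<\infty$. Let $n_i$ be integers with
$\sum_in_i=n\ge1$, and let $r>0$. There is a Borel function
$S:X\setminus\Omega\to(r,\infty)$ with
\begin{equation}\label{eq:area}
 |\{x\in X\setminus\Omega:S(x)\le r+t\}|\le\ell t+\pi nt^2,\qquad t\ge0,
\end{equation}
and a Lipschitz function $h:X\to[0,H(r)]$, constant on each $\omega_i$, such
that
\begin{equation}\label{eq:h}
 \sum_in_ih(\omega_i)\ge nH(r),\qquad
 h\le H(S)\quad\text{and}\quad|\nabla h|\le\eta(S)
 \quad\text{a.e.\ on }X\setminus\Omega .
\end{equation}
\end{Proposition}

\begin{proof}
We construct times $0=t_0<t_1<\cdots$ and sets
$\Omega=K^0\subset K^1\subset\cdots$. Suppose that $K^j$ is compact with
finitely many components. The degree of a component is, by definition, the sum
of the $n_i$ over the $\omega_i$ which it contains. These degrees are integers
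with sum $n$. If more than $n$ components have positive degree, select $n$ of
them, and otherwise select all those of positive degree. Call the selected
components \emph{active}, and let $Y^j$ be their union. There are at most $n$
active components, and their total degree is at least $n$.

Let $\delta_j>0$ be the first $\delta$ at which two of the sets
\[
 C_\delta\quad(C\text{ an active component}),\qquad
 C\quad(C\text{ an inactive component})
\]
meet. If $K^j$ is connected, set $\delta_j=\infty$. Put
\[
 t_{j+1}=t_j+\delta_j,\qquad K^{j+1}=K^j\cup(Y^j)_{\delta_j}.
\]
If $\delta_j<\infty$, then $K^{j+1}$ has fewer components than $K^j$. The
construction therefore ends after finitely many steps, with $t_{j+1}=\infty$
and $K^{j+1}=X$. Define
\[
 S(x)=r+t_j+\dist(x,Y^j)\qquad\text{for }x\in K^{j+1}\setminus K^j .
\]

Applying the second inequality of \eqref{eq:Steiner} to the active components,
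we find by induction that $\per(K^j)\le\ell+2\pi nt_j$ whenever $t_j<\infty$.
The first inequality then gives, for $0\le\delta\le\delta_j$,
\[
 |\{r+t_j<S\le r+t_j+\delta\}|=|(Y^j)_\delta\setminus K^j|
 \le(\ell+2\pi nt_j)\delta+\pi n\delta^2
 =\int_{t_j}^{t_j+\delta}(\ell+2\pi nt)\dd t .
\]
Summation over the steps proves \eqref{eq:area}.

Now let $h=\sum_jh_j$, where
\[
 h_j(x)=\int_{\min\{\dist(x,Y^j),\,\delta_j\}}^{\delta_j}
 \eta(r+t_j+\delta)\dd\delta .
\]
Each $h_j$ is Lipschitz, with values between $0$ and
$H(r+t_j)-H(r+t_{j+1})$. It takes the upper value on the active components of
$K^j$. It vanishes on the inactive components, which are at distance at least
$\delta_j$ from $Y^j$, and outside $K^{j+1}$. Thus $h_j$ is constant on each
$\omega_i$, and
\[
 \sum_in_ih_j(\omega_i)\ge n\bigl(H(r+t_j)-H(r+t_{j+1})\bigr).
\]
Summing over $j$ proves the first assertion in \eqref{eq:h}. The gradient of
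$h_j$ vanishes almost everywhere outside $K^{j+1}\setminus K^j$, and is
bounded by $\eta(S)$ on that set. These sets are disjoint, so
$|\nabla h|\le\eta(S)$. Finally, on $K^{j+1}\setminus K^j$ the summands with
index less than $j$ vanish, $h_j=H(S)-H(r+t_{j+1})$, and the later summands
add up to at most $H(r+t_{j+1})$. Hence $h\le H(S)$.
\end{proof}

\section{The lower bound}\label{sec:lower}

\subsection{Reduction to regular configurations}

We call a configuration \emph{regular} if it is smooth and, in the case
$X=\RR^2$, satisfies $|\varphi|=1$ and $D\varphi=0$ outside a compact set. In
the latter case $Q$ and $B$ vanish near infinity, and $\int\mu\dd x=\int
B\dd x$ is $2\pi$ times the winding number of $\varphi$ on a large circle. Fix
a smooth $\psi:\RR\to[0,1]$ with $\psi=1$ on $(-\infty,0]$ and $\psi=0$ on
$[1,\infty)$. The following approximation is of a standard kind.

\begin{Lemma}\label{lem:approx}
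For every configuration $(\varphi,A)$ there are regular configurations
$(\varphi_j,A_j)$ of the same degree which converge to it in $H^1_{\rm loc}$
and satisfy $E(\varphi_j,A_j)\to E(\varphi,A)$. In particular, the degree is
an integer.
\end{Lemma}

\begin{proof}
On a disc or a torus, $\calE$ and $\mu$ are continuous maps from $H^1$ to
$L^1$, by the embedding $H^1\subset L^4$. On the torus the lemma thus follows
from the density of smooth sections and connections.

In the plane, let $\epsilon_j=j^{-1}+\int_{|x|>j}\calE\dd x$. On the disc
$\{|x|\le j+1\}$ choose a smooth pair within $j^{-1}$ of $(\varphi,A)$ in
$H^1$, whose densities $\calE$ and $\mu$ are within $j^{-1}$ of the original
ones in $L^1$. For some $t\in(j,j+1)$, the integral of its energy density over
the circle $\{|x|=t\}$ is at most $\epsilon_j$. Since
$V(\rho)\ge\frac12(1-\rho)^2$, the one-dimensional Sobolev inequality gives
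$|\rho-1|\le C\epsilon_j^{1/2}\le\frac12$ on this circle for large $j$. Write
the field there as $(1+\sigma(\vartheta))v(\vartheta)$ with $|v|=1$, and write
the tangential part of $Q$ as the one-form $\alpha(\vartheta)\dd\vartheta$.
For $|x|>t$ replace the pair by
\[
 \bigl(1+\psi(|x|-t)\sigma\bigr)v,\qquad
 \Imag(\bar v\dd v)-\psi(|x|-t)\,\alpha\dd\vartheta .
\]
By \eqref{eq:polar}, the new pair has energy at most $C\epsilon_j$ in
$\{t<|x|<t+1\}$ and no energy in $\{|x|\ge t+1\}$.

The scalar field and the tangential part of the potential are continuous
across the circle. Hence the field is locally Lipschitz, and the potential and
its distributional curl are locally bounded. We mollify the pair near the
circle, using a cutoff supported in $\{j<|x|<j+1\}$. As the mollification
scale tends to zero, the field converges uniformly and in $H^1$, and the
potential and its curl converge in $L^2$. So we can make the change of $\calE$
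and $\mu$ smaller than $j^{-1}$ in $L^1$. The resulting pairs are regular, and
their energies converge to $E(\varphi,A)$. Since $|\mu|\le\calE$, their
degrees converge to $\deg(\varphi,A)$. Being integers, they are eventually
equal to it.
\end{proof}

\subsection{The contribution of one level}

Let $(\varphi,A)$ be regular, of degree $n\ge1$. Let $\pi d^2=|X|/n$, with
$d=\infty$ in the plane. By Sard's theorem, $f(r)$ is a regular value of
$\rho$ for almost every $r>0$. For such $r$,
\[
 \Omega_r=\{\rho\le f(r)\}=\{R\le r\}
\]
is a compact smooth domain with finitely many components $\omega_i$. Let
$\ell(r)$ be the length of its boundary. The numbers
\[
 n_i=\frac1{2\pi}\left(\int_{\omega_i}B\dd x
 +\oint_{\partial\omega_i}Q\cdot\mathrm dx\right)
\]
are integers. Indeed, if $\partial\omega_i\neq\emptyset$, the bundle is
trivial over $\omega_i$, and $n_i$ is the total winding number of $\varphi$
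along $\partial\omega_i$. Otherwise $\omega_i$ is the whole torus and $n_i=n$.
Let $h$ be a bounded Lipschitz function which is constant on each $\omega_i$.
Stokes' theorem for $hQ$ on $X\setminus\Omega_r$, together with
$\curl Q=-B$, gives
\begin{equation}\label{eq:Stokes}
 2\pi\sum_in_ih(\omega_i)=\int_XhB\dd x
 -\int_{X\setminus\Omega_r}\nabla^\perp h\cdot Q\dd x .
\end{equation}
The choice $h=1$ shows that $\sum_in_i=n$, that is,
\begin{equation}\label{eq:fluxoid}
 2\pi n=\int_{\Omega_r}B\dd x+\oint_{\partial\Omega_r}Q\cdot\mathrm dx .
\end{equation}
Define
\[
\begin{split}
 L_r(q,\xi)&=\int_r^\infty
 \bigl((q-\gamma)_+|\eta'|+(\xi-b)_+\eta\bigr)\dd s,\\
 \calD_r(d)&=\pi\int_r^\infty|N'(s)|\bigl((s-r)^2-d^2\bigr)_+\dd s,
 \qquad \calD_r(\infty)=0 .
\end{split}
\]

\begin{Lemma}\label{lem:level}
For almost every $r>0$,
\begin{equation}\label{eq:level}
\begin{split}
 &2\pi n\int_r^\infty(\eta-s\Psi)\dd s+n\calD_r(d)\\
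 &\qquad\le H(r)\int_{\Omega_r}|B|\dd x
 +\int_{X\setminus\Omega_r}L_r(|Q|,|B|)\dd x+r\Psi(r)\ell(r).
\end{split}
\end{equation}
\end{Lemma}

\begin{proof}
Apply Proposition~\ref{prop:growth} to $\Omega_r$ and insert $h$ in
\eqref{eq:Stokes}. This gives
\begin{equation}\label{eq:tested}
 2\pi nH(r)\le H(r)\int_{\Omega_r}|B|\dd x
 +\int_{X\setminus\Omega_r}\bigl(\eta(S)|Q|+H(S)|B|\bigr)\dd x .
\end{equation}
For $q,\xi\ge0$ and $S\ge r$, the definitions \eqref{eq:HkN} yield
\begin{equation}\label{eq:Young}
 \eta(S)q+H(S)\xi-N(S)
 =\int_S^\infty\bigl((q-\gamma)|\eta'|+(\xi-b)\eta\bigr)\dd s\le L_r(q,\xi).
\end{equation}
The area of $\{S\le s\}$ is bounded both by \eqref{eq:area} and by
$|X|=\pi nd^2$. Therefore
\[
\begin{split}
 \int_{X\setminus\Omega_r}N(S)\dd x
 &=\int_r^\infty|N'(s)|\,|\{S\le s\}|\dd s\\
 &\le\int_r^\infty|N'(s)|
 \Bigl(\ell(r)(s-r)+\pi n\min\{(s-r)^2,d^2\}\Bigr)\dd s\\
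 &=r\Psi(r)\ell(r)+2\pi n\int_r^\infty s\Psi\dd s-n\calD_r(d).
\end{split}
\]
In the last step we integrated by parts and used $N=-(s\Psi)'$. Combining this
with \eqref{eq:tested} and \eqref{eq:Young} proves \eqref{eq:level}.
\end{proof}

The functions $S$ and $h$ do not appear in \eqref{eq:level}, so their
dependence on $r$ need not be measurable.

\subsection{Integration over the levels}

Set
\begin{equation}\label{eq:calD}
 \calD(d)=\int_0^\infty w'(r)\calD_r(d)\dd r\ge0 .
\end{equation}

\begin{Proposition}\label{prop:lower}
Every configuration of degree $n\ge1$ on $X$ satisfies
\begin{equation}\label{eq:lower}
 E(\varphi,A)\ge nE_*+n\calD(d)+\int_X\calR\dd x .
\end{equation}
\end{Proposition}

\begin{proof}
Assume first that the configuration is regular. Multiply \eqref{eq:fluxoid} by
$-k'=2\theta\tau ff'$ and integrate in $r$. The function $R$ is smooth on
$\{0<\rho<1\}$, the positive unit tangent of $\partial\Omega_r$ is
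$\nabla^\perp R/|\nabla R|$, and $J=ff'\,\nabla^\perp R\cdot Q$ is integrable.
The coarea formula therefore gives
\begin{equation}\label{eq:Jacobian}
 2\pi nk(0)=\int_Xk(R)B\dd x+\int_{\{0<\rho<1\}}2\theta\tau J\dd x .
\end{equation}

Next multiply \eqref{eq:level} by $w'(r)>0$ and integrate in $r$. Since
$w(0+)=0$ and $w\Psi=P$, Fubini's theorem turns the left side into
\begin{equation}\label{eq:leftside}
 2\pi n\int_0^\infty(w\eta-sP)\dd s+n\calD(d).
\end{equation}
On the right side all integrands are nonnegative. A point $x$ belongs to
$\Omega_r$ exactly when $r\ge R(x)$. The first two terms thus contribute the
integral over $X$ of
\[
 |B|\int_R^\infty w'H\dd r+\int_0^Rw'(r)L_r(|Q|,|B|)\dd r
 =\Lambda_R(|Q|)+M_R(|B|)-k(R)|B| .
\]
Here we used Fubini's theorem again, together with the following consequence
of \eqref{eq:Nidentities}:
\[
 \int_R^\infty w'H\dd r=\int_R^\infty\bigl(w(s)-w(R)\bigr)\eta(s)\dd s
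 =b(R)-k(R)-w(R)H(R).
\]
By \eqref{eq:split} and the coarea formula, the third term contributes
\[
 \int_0^\infty2(1-\theta)f'^2\,\ell(r)\dd r
 =\int_{\{0<\rho<1\}}2(1-\theta)f'|\nabla\rho|\dd x .
\]

We add the resulting inequality to \eqref{eq:Jacobian}. As $k\ge0$, the sum of
the right sides is at most $\int_X\calF\dd x$. By \eqref{eq:leftside},
\eqref{eq:Nidentities} and \eqref{eq:Estar}, the sum of the left sides is
\[
 2\pi n\left(b(0)-\int_0^\infty sP\dd s\right)+n\calD(d)=nE_*+n\calD(d).
\]
Proposition~\ref{prop:pointwise} now proves \eqref{eq:lower} for regular
configurations.

In general, take the approximations of Lemma~\ref{lem:approx}. Along a
subsequence, the scalar fields and their covariant derivatives converge almost
everywhere. The density $\calR$ is nonnegative, and is a continuous function
of $(\varphi,D\varphi)$ where $0<|\varphi|<1$. Fatou's lemma completes the
proof.
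\end{proof}

\section{Rigidity, repulsion and the lower critical field}\label{sec:proofs}

\subsection{The case of equality}

\begin{Lemma}\label{lem:rigidity}
Let $(\varphi,A)$ be a configuration on $\RR^2$ with degree $n\ge1$ and energy
$nE_*$. Then it is gauge equivalent to a translate of the unit vortex. In
particular, $n=1$.
\end{Lemma}

\begin{proof}
By Proposition~\ref{prop:lower}, $\calR=0$ almost everywhere, and
$(\varphi,A)$ minimizes the energy in its degree class. Compactly supported
variations preserve the degree, so $(\varphi,A)$ is a weak solution of the
Euler--Lagrange equations. In a Coulomb gauge on any disc these form a
semilinear elliptic system, and the solution is smooth; see \cite[Ch.~V]{JT}
or \cite[Ch.~3]{SS}. Hence $\rho$ is continuous. On $\{\rho>0\}$ both $\rho$
and $Q$ are smooth, and
\begin{equation}\label{eq:rhoEL}
 \Delta\rho=\rho|Q|^2-\beta\rho(1-\rho^2).
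\end{equation}

The open set $\{0<\rho<1\}$ is nonempty. Otherwise either $\rho\equiv0$, which
has infinite energy, or $\rho\ge1$ everywhere. In the second case $\rho-1$ is
a nonnegative subharmonic function in $L^2(\RR^2)$, and so vanishes. Then
$Q=0$ by \eqref{eq:rhoEL}, and $E=0$, which is false.

Let $U$ be a component of $\{0<\rho<1\}$. Since $0<\theta<1$, both squares in
\eqref{eq:calR} vanish on $U$. This means that
\begin{equation}\label{eq:equality}
 |\nabla R|=1,\qquad Q=\gamma(R)\nabla^\perp R .
\end{equation}
Substituting $\rho=f(R)$ in \eqref{eq:rhoEL} and comparing with
\eqref{eq:vortex} gives $\Delta R=1/R$. The Hessian of $R$ annihilates the
unit vector $\nabla R$, so in two dimensions it is determined by its trace:
\[
 \nabla^2R=\frac1R(I-\nabla R\otimes\nabla R),\qquad\text{that is,}\qquad
 \nabla^2(R^2/2)=I .
\]
Hence $R\nabla R=x-x_0$ on $U$ for some $x_0$, and taking lengths gives
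$R=|x-x_0|$. At a boundary point $x$ of $U$ we have $\rho(x)=f(|x-x_0|)$ and
$\rho(x)\notin(0,1)$, which forces $x=x_0$. Thus $U=\RR^2\setminus\{x_0\}$.

Translate so that $x_0=0$. By \eqref{eq:equality}, the quantities $\rho$, $Q$
and $B=-\curl Q$ agree with those of the unit vortex away from the origin. So
$A-A_*$ is curl-free, and after a gauge transformation $A=A_*$. Equality of
the fields $Q$ then shows that $\varphi/\varphi_*$ is a constant of modulus
one.
\end{proof}

\subsection{Separated vortices and the repulsion term}

For $T\ge2$, replace $(f,a)$ in \eqref{eq:ansatz} by
\[
 1-\psi(r-T+1)(1-f),\qquad \psi(r-T+1)\,a .
\]
This \emph{truncated vortex} is regular, has degree one, and has no energy
outside the disc of radius $T$. By Proposition~\ref{prop:profile}, its energy
is at most $E_*+Ce^{-cT}$. Suppose that $X$ contains $n$ disjoint embedded
closed discs of radius $T$. Place a truncated vortex in each, and glue them to
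the vacuum $(1,0)$ outside by the transition functions $e^{i\vartheta}$. In
the plane this amounts to multiplying the scalar fields and adding the
potentials. We obtain a configuration of degree $n$ with
\begin{equation}\label{eq:upper}
 E\le n\bigl(E_*+Ce^{-cT}\bigr).
\end{equation}

\begin{Lemma}\label{lem:repulsion}
For all $d>0$ one has $\calD(d)\ge c(1+d)^{-2}e^{-2\sqrt2\,d}$.
\end{Lemma}

\begin{proof}
If $r\le1$ and $s\ge d+2$, then $(s-r)^2-d^2\ge1$. Hence
$\calD(d)\ge\pi w(1)N(d+2)$. On $[1,\infty)$, Lemma~\ref{lem:weights}(i) gives
$\eta\ge c\gamma\ge-cb'/2$, so that
\[
 N(s)\ge\int_s^\infty b\eta\dd t\ge\frac c4\,b(s)^2,\qquad s\ge1 .
\]
For the operator $-\partial_r^2+r^{-1}\partial_r+2$, the function $a$ is a
supersolution and $e^{-\sqrt2r}$ is a subsolution. Both tend to zero, so the
maximum principle gives $a\ge ce^{-\sqrt2r}$ on $[1,\infty)$. Therefore
\[
 b(s)=\int_s^\infty\frac{2af^2}t\dd t\ge\frac cs\,e^{-\sqrt2s},\qquad s\ge1,
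\]
and the lemma follows.
\end{proof}

\subsection{Proofs of the main results}

The map $(\varphi,A)\mapsto(\bar\varphi,-A)$ preserves the energy and reverses
the degree. In the two theorems we may therefore assume $n\ge0$.

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
For $n=0$ the vacuum has zero energy. Let $n\ge1$.
Proposition~\ref{prop:lower} gives $E\ge nE_*$, and letting $T\to\infty$ in
\eqref{eq:upper} shows that $nE_*$ is the infimum. By
Lemma~\ref{lem:rigidity}, it is attained only if $n=1$, and then exactly by
the translates of the unit vortex and their gauge transforms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Drop the nonnegative integral in \eqref{eq:lower} and apply
Lemma~\ref{lem:repulsion}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:field}]
In degree $n$ one has $\calG=E-2\pi n\hex$. Let $0\le\hex\le h_{c_1}$. If
$n\ne0$, then $\calG>0$ by Theorem~\ref{thm:torus}. If $n=0$, then
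$\calG=E\ge0$, with equality only for the Meissner states.

Now let $\hex=h_{c_1}+\varepsilon$ with $\varepsilon$ small. Choose
$T=C_0|\log\varepsilon|$, with $C_0$ so large that the error $Ce^{-cT}$ in
\eqref{eq:upper} is at most $\pi\varepsilon$. A square torus of side at least
$3T$ contains at least $|X|/(36T^2)$ disjoint embedded closed discs of radius
$T$. Hence
\[
 \min\calG\le-\frac{\pi\varepsilon|X|}{36T^2}<0 .
\]
A minimizer must therefore have degree $n\ge1$, and Theorem~\ref{thm:torus}
gives
\[
 \min\calG\ge n\left(c\,\frac{e^{-2\sqrt2\,d}}{(1+d)^2}-2\pi\varepsilon\right)
 \ge n\bigl(ce^{-5d}-2\pi\varepsilon\bigr).
\]
Comparing the two bounds, we obtain $n/|X|\ge1/(72T^2)$ and
$ce^{-5d}<2\pi\varepsilon$. For small $\varepsilon$ the latter implies
$d\ge\frac16|\log\varepsilon|$. Since $n/|X|=1/(\pi d^2)$, this proves
\eqref{eq:density}.
\end{proof}

\section*{Notation}

\begin{longtable}{@{}>{$}l<{$}p{0.72\textwidth}@{}}
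\toprule
\textbf{Symbol} & \textbf{Meaning}\\
\midrule
\endhead
X & The plane or a flat torus.\\
n,\ d & Degree, and radius of a disc of area $|X|/|n|$.\\
E,\ \calE,\ E_* & Energy, energy density, and energy of the unit vortex; see \eqref{eq:energy}.\\
\rho,\ Q,\ J & Modulus, gauge-invariant phase gradient, and Jacobian; see \eqref{eq:polar}.\\
f,\ a,\ \gamma,\ b & Profiles of the unit vortex; see \eqref{eq:ansatz} and \eqref{eq:gammab}.\\
R,\ \Omega_r,\ \ell(r) & The function $f^{-1}(\rho)$, its sublevel sets, and their perimeters.\\
\tau,\ y,\ P & Bogomolny ratio, $y=a\tau$, and radial stress; see \eqref{eq:tau} and \eqref{eq:P}.\\
\zeta,\ \eta,\ \Psi,\ w,\ \theta & Weights; see Definition~\ref{def:weights}.\\
H,\ k,\ N & Integrals of the weights; see \eqref{eq:HkN}.\\
\Lambda_R,\ M_R & Current and magnetic terms of the lower bound; see \eqref{eq:LambdaM}.\\
\calF,\ \calR & Comparison density and sum of squares; see \eqref{eq:calF} and \eqref{eq:calR}.\\
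K_s,\ \per(K) & Parallel set and outer Minkowski content; see Section~\ref{sec:growth}.\\
\calD(d) & Repulsion term; see \eqref{eq:calD}.\\
\calG,\ \hex,\ h_{c_1} & Gibbs energy, applied field, and lower critical field.\\
\bottomrule
\end{longtable}

\end{document}
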